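\documentclass[10pt, a4paper]{article}
\usepackage{amsmath,amssymb}

\title{On singularities of orbit closures over tame and wild quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{kor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newenvironment{pf}{\noindent{\em Proof.}\hspace*{6pt}}{\hspace*{12pt}$\Box$\par\medskip}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\newcommand{\dv}{\underline{\dim}\,}
\newcommand{\clo}[1]{\overline{O}(#1)}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
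\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\maketitle

\begin{abstract}
We study orbit closures for quivers of infinite representation type in
characteristic zero. Such a quiver is tame if and only if the normalisation
of every orbit closure has rational singularities. For all tame quivers we
classify the normal orbit closures, and we show that they are exactly the
Cohen--Macaulay ones and exactly the unibranch ones. Orbit closures of
preprojective modules are normal with rational singularities even over wild
quivers.
\end{abstract}

\section{Introduction}

Let $Q$ be a finite connected quiver without oriented cycles. Its
representations of a given dimension vector form an affine space, in which the
isomorphism classes are the orbits of a product of general linear groups. The
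closure $\clo{M}$ of the orbit of $M$ consists of the degenerations of $M$.
One would like to know which singularities these varieties have, and how they
reflect the representation type of $Q$.

The usual first step is to look at minimal degenerations. Olbricht \cite{Ol}
showed that over almost all wild quivers the minimal disjoint degenerations
between preprojective modules have unbounded codimension. Over a tame quiver
every minimal disjoint degeneration has codimension at most two \cite{BFW}.
In this paper we treat the singularities themselves, at all points of the
orbit closure, for quivers of infinite type over a field of characteristic
zero.

The model is the theorem of Bobi\'nski and Zwara \cite{BZ} that orbit closures
in types $A$ and $D$ have rational singularities. It does not carry over
directly. Zwara \cite{Zw2} found an orbit closure for the Kronecker quiver
which is neither unibranch nor Cohen--Macaulay, and Chindris \cite{Ch}
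transported it to every quiver of infinite type. The problem of deciding which
orbit closures behave well is stated in \cite{Bo}, and three partial answers
are closest to our results. Orbit closures of preprojective modules are
unibranch \cite{Zw1}. Over tame quivers the closures of maximal orbits are
normal \cite{Bo}. Finally, L\H{o}rincz and Weyman \cite{LW}, extending work of
Sutar \cite{Su}, proved over tame quivers that the normalisation of $\clo{M}$
has rational singularities when $\clo{M}$ can be resolved by choosing a single
submodule.

Theorem \ref{thm_normal} solves the problem for all tame quivers. Normality,
the Cohen--Macaulay property, being unibranch and having rational
singularities are equivalent for $\clo{M}$. They fail exactly when a general
module whose dimension vector is the null root is both a submodule and a
quotient of $M$. So the mechanism behind Zwara's example is the only
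obstruction.

Theorem \ref{thm_tame} says that normalising removes this obstruction: over a
tame quiver the normalisation of every orbit closure has rational
singularities. This fails for every wild quiver, so it characterises tameness.
Theorem \ref{thm_preproj} shows that preprojective modules never cause such a
failure. In particular all the singularities arising from the families in
\cite{Ol} are rational.

The proofs reduce a module step by step. Preprojective summands are removed by
reflection functors, and preinjective ones by duality. The main difficulty is
the regular part. We remove it one socle layer at a time, replacing a
Grassmannian by an affine complete intersection with a reductive group action.
Such complete intersections were used by Kraft and Procesi \cite{KP} for
conjugacy classes. That the replacement does not change cohomology follows
from a weight estimate, by Teleman's method \cite{Te,HL}. Resolutions by flags
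of submodules go back to Reineke \cite{Re}, and the result of \cite{LW} starts
one of our inductions.

Section 2 contains the reductions which work for all quivers. In section 3 we
state the theorems and prove them up to one proposition, to which section 4 is
devoted. We do not know whether the theorems hold in positive characteristic,
and we do not determine the equations of the orbit closures.

\section{Basic notions and notation}

The field $k$ is algebraically closed of characteristic zero. The quiver $Q$ is
finite, connected, without oriented cycles and of infinite representation
type. Modules are finite-dimensional modules over $\Lambda=kQ$. We use
\cite{Ri,SS} for their basic theory. We put $[X,Y]=\dim\Hom(X,Y)$,
$[X,Y]^1=\dim\Ext^1(X,Y)$ and $\langle X,Y\rangle=[X,Y]-[X,Y]^1$. The last
number depends only on the dimension vectors. A module $X$ is \emph{rigid} if
$[X,X]^1=0$. We write $D$ for the duality and $\tau=D\Ext^1(-,\Lambda)$ for the
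Auslander--Reiten translation, which is left exact. With $I_x$ the
indecomposable injective at $x$, every module has the standard resolution
\[
 0\to N\to E^0(N)=\bigoplus_x I_x\otimes N_x
 \xrightarrow{\ \varphi_N\ } E^1(N)=\bigoplus_{x\to y}I_x\otimes N_y\to 0 .
\]

Let $\Rep(d)$ be the space of representations of dimension vector $d$, and let
$\cM$ be the disjoint union of the stacks $[\Rep(d)/\GL(d)]$. Open sets of
$\cM$ are invariant open sets, and complexes on $\cM$ are bounded equivariant
complexes of coherent sheaves. A family $\cN$ of modules over $B$ defines a
morphism $B\to\cM$. For smooth $B$ this morphism is smooth if the maps
$T_bB\to\Ext^1(\cN_b,\cN_b)$ are onto. We write $\cF(\cN)$ for the derived
pull-back of a complex $\cF$. In particular $\Aut(N)$ acts on the derived fibre
$\cF(N)$.

The complexes we study come with a unit $\cO\to\cF$.

\begin{defn}
Such a complex is \emph{good} if its cohomology sheaves vanish in positive
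degrees. It is \emph{very good} if in addition $\cO$ maps onto the cohomology
sheaf in degree zero.
\end{defn}

Both conditions are open, are preserved by every derived pull-back, and descend
along smooth surjections.

For a module $M$ choose an equivariant projective resolution of singularities
$\pi:Z_M\to\clo{M}$ and put $\cR_M=R\pi_*\cO_{Z_M}$. Recall that
$Rf_*\cO=\cO$ for a proper birational morphism $f$ of smooth varieties. Hence
$\cR_M$ does not depend on the resolution, and its pull-back along a smooth
morphism can be computed from any resolution of the preimage of $\clo{M}$. The
complex $\cR_M$ is good if and only if the normalisation of $\clo{M}$ has
rational singularities. It is very good if and only if $\clo{M}$ is normal
with rational singularities. Rational singularities are Cohen--Macaulay.

We need two instances of the weight argument of \cite{Te,HL}. Weights of a
complex mean weights of its cohomology, and $\cG(z)$ is the derived fibre at
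$z$.

\begin{lem}\label{weights}
Let $\cG$ be a bounded equivariant complex of coherent sheaves on $X$, where
$X$ is as follows.
\begin{enumerate}
\item[(a)] Let $X$ be a smooth projective $k^*$-variety. For a fixed point $z$
let $p(z)$ be the sum of the positive weights of $T_zX$. If the weights of
$\cG(z)$ are at least $c-p(z)$ for all fixed points $z$, then the weights of
$R\Gamma(X,\cG)$ are at least $c$.
\item[(b)] Let $\GL(L)$ act on $X=X_0\times\Hom(A,L)\times\Hom(L,B)$, where
$X_0$ is smooth with trivial action and $m=\dim A-\dim L\ge0$. Let $X^\circ$ be
the set of $(x,a,b)$ with $a$ onto. Suppose that for each decomposition
$L=L'\oplus C$ with $t=\dim C>0$, and each $z=(x,a,b)$ with $\im a=L'$ and
$b(C)=0$, the scaling of $C$ has weights greater than $-t(m+t)$ on $\cG(z)$.
Then
\[ R\Gamma(X,\cG)^{\GL(L)}\cong R\Gamma(X^\circ,\cG)^{\GL(L)} .\]
\end{enumerate}
\end{lem}

\begin{pf}
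The local cohomology of $\cG$ along a smooth stratum $Y$ with normal bundle
$\nu$ has an exhaustive filtration whose factors are shifts of
$R\Gamma(Y,\cG|_Y\otimes\det\nu\otimes\Sym^i\nu)$. Suppose that $Y$ is an
affine bundle over its fixed locus with negative weights along the fibres, and
that $\nu$ has positive weights. Then functions along the fibres have
nonnegative weights. So all weights of these factors are at least the least
weight of $\cG(z)\otimes\det\nu(z)$ at a fixed point $z$. Applying this to the
Bia{\l}ynicki-Birula strata for limits at infinity gives (a).

In (b) we stratify $X\setminus X^\circ$ by the corank $t$ of $a$. The stratum is
$\GL(L)\times^PY$, where $Y=\{\im a=L'\}$ and $P$ stabilises $L'$. Its normal
space $\Hom(\ker a,C)$ has weight one and dimension $t(m+t)$. Hence the
cohomology groups on $Y$ have positive weights. The invariants on the stratum
are obtained from them by taking $P$-cohomology. The unipotent radical
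$\Hom(C,L')$ has weight $-1$, so taking its cohomology does not lower weights.
The scaling of $C$ is central in the Levi factor, so no invariants remain.
\end{pf}

If $\cG$ is the direct image of a perfect complex $\cF$ on the zero scheme of a
regular section of a bundle $\mathcal E$, then the weights of $\cG(z)$ occur in
$\cF(z)\otimes\bigwedge\mathcal E(z)^*$. We will always estimate them in this
way.

Now let $F$ be rigid and $M\subset F$. Every submodule $G\subset F$ satisfies
$\Ext^1(G,F)=0$. So the Grassmannian of submodules of dimension vector $\dv M$
is open in a vector bundle, with fibres $\Hom(G,F)$, over an open part of
$\cM$. Pulling back $Z_M$ we get a smooth irreducible projective
$\Aut(F)$-variety $\Sigma(M,F)$ of dimension $[M,F]-[M,M]$. It resolves the
closure of the set of submodules isomorphic to $M$. We denote the universal
submodule by $G$ and the universal quotient by $V=\bigoplus_xV_x$.

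\begin{defn}
The pair $(M,F)$ is \emph{good} if $H^i(\Sigma(M,F),\Sym(V^w))=0$ for all
$i>0$ and all $w$. It is \emph{very good} if in addition $\Sym(F^w)$ maps onto
$H^0(\Sigma(M,F),\Sym(V^w))$ for all $w$.
\end{defn}

By Cauchy's formula one may instead test all tensor products of Schur functors
of the $V_x$. We call sums of these \emph{polynomial bundles}. Any other
resolution of the same closure may replace $\Sigma(M,F)$.

\begin{lem}\label{koszul}
Let $(M,F)$ be (very) good.
\begin{enumerate}
\item[(a)] Let $\Ext^1(F,W)=0$. On $\Sigma(M,F)\times\Hom(F,W)$ consider the
Koszul complex of the section $\varphi|_G$ of the bundle $\Hom(G,W)$. Its
direct image on $\Hom(F,W)$ is (very) good.
\item[(b)] If $F=E^0(M)$, then $\cR_M$ is (very) good.
\end{enumerate}
\end{lem}

\begin{pf}
(a) The direct image on $\Sigma(M,F)$ is the symmetric algebra of the complex
$\Hom(G,W)^*\to\Hom(F,W)^*$ in degrees $-1,0$. If $W^0\to W^1$ is an injective
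resolution of $W$, this complex is quasi-isomorphic to
$\Hom(V,W^1)^*\to\Hom(V,W^0)^*$, since both are dual to $R\Hom(V,W)$. As
$\Hom(V,I_x)^*=V_x$, we obtain a complex of polynomial bundles in nonpositive
degrees. This proves goodness. The same construction with $F$ in place of $V$
resolves $\Sym\Hom(F,W)^*$. For a very good pair it maps onto the global
sections of the previous complex.

(b) Take $W=E^1(M)$. The section is transversal, and its zero set is the total
space of $\Hom(V,W)$. On the set of surjections $F\to W$ the kernels define a
smooth morphism onto the component of $\cM$ containing $M$. Over this set we
have $G=\ker\varphi$, so the total space resolves the preimage of $\clo{M}$.
\end{pf}

\begin{lem}\label{reflect}
Let $F$ be rigid without projective summands and $M\subset F$. If
$(\tau M,\tau F)$ is (very) good, then so is $(M,F)$.
\end{lem}

\begin{pf}
Up to changing the signs of the arrows, which does not affect submodules, $\tau$
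is a composition of reflection functors at sinks \cite{Ga}. So it suffices to
pass from $(\sigma M,\sigma F)$ to $(M,F)$, where $\sigma$ is the reflection at
a sink $x$ and the simple projective $S_x$ is not a summand of $F$. Write
$M=M'\oplus S_x^m$ with $m$ maximal.

Let $G'$ and $V'$ be the universal modules on
$\Sigma'=\Sigma(\sigma M,\sigma F)$. Put $B=\bigoplus_{y\to x}V'_y$ and
$v=\dim F_x-\dim M_x$. Then
\[ \rk V'_x=\rk B-v-m .\]
In the Grassmann bundle of rank $v$ quotients $B\to V_x$ let $\Sigma$ be the
zero scheme of $V'_x\to V_x$. Its points are points of $\Sigma'$ together with
a submodule $G\subset F$ of dimension vector $\dv M$ such that $G_y=G'_y$ for
$y\ne x$.

Up to change of bases, the same data can be chosen in the following order.
First take a point of $Z_{\sigma M}$ at which $G'_x\to\bigoplus G'_y$ is
injective. Then take a linear map from the cokernel to $G_x$, and finally an
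embedding of the resulting module $G$ into $F$. This shows that $\Sigma$ is
smooth and irreducible. At a general point $G\cong M$ and $G'=\sigma G$, so
$\Sigma$ may replace $\Sigma(M,F)$. Its dimension is
\[ [M,F]-[M,M]=[M',F]-[M',M']+mv=\dim\Sigma'+mv ,\]
which is the expected one. Hence $\cO_\Sigma$ is resolved by the bundles
$\bigwedge^j(V'_x\otimes V_x^*)$.

Tensor these with a Schur functor $S_\lambda V_x$. The resulting Schur functors
$S_\mu V_x$ have all $\mu_i\ge-\rk V'_x\ge-(\rk B-v)$. By Bott's theorem
\cite[4.1]{We} they have no higher direct images on $\Sigma'$, and the direct
image is $S_\mu B$ if $\mu\ge0$ and zero otherwise. So the direct image of a
polynomial bundle on $\Sigma$ is a complex of polynomial bundles on $\Sigma'$
in nonpositive degrees. Its term in degree zero arises by substituting $B$ for
$V_x$. Both assertions follow, because $\bigoplus F_y\to V_x$ factors through
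$F_x$.
\end{pf}

The next lemma trades an arbitrary preprojective part for a projective one, and
reduces the question to a single point.

\begin{lem}\label{transfer}
Let $M'$ have no preprojective summand, let $F\supset M'$ be injective, and let
$n\ge0$.
\begin{enumerate}
\item[(a)] For large $w$ there is a projective module $P_w$ such that
$P_w\oplus\tau^nM'$ degenerates into $\Lambda^w\oplus\tau^nF$.
\item[(b)] Let $M=P\oplus M'$ with $\tau^nP=0$, and let $F=E^0(M)$. If
$\cR_{P_w\oplus\tau^nM'}$ is (very) good at $\Lambda^w\oplus\tau^nF$ for all
large $w$, then $\cR_M$ is (very) good.
\end{enumerate}
\end{lem}

\begin{pf}
Put $M_n=\tau^nM'$ and $F_n=\tau^nF$. Let $Z$ be the total space of
$\Hom(V,D\Lambda^w)$ over $\Sigma(\tau M_n,\tau F_n)$. It is proper over
\[ \mathbb E=\Hom(\tau F_n,D\Lambda^w)=\Ext^1(F_n,\Lambda^w).\]
The middle terms $N_\xi$ define a smooth morphism $\mathbb E\to\cM$, because
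$F_n$ is rigid and $\Lambda$ is projective.

A general point of $\Sigma(\tau M_n,\tau F_n)$ is $\tau G$ for a submodule
$G\cong M_n$ of $F_n$. The fibre of $Z$ there is $\Ext^1(F_n/G,\Lambda^w)$. For
large $w$ the middle term $P_w$ of a general such extension satisfies
$\Ext^1(P_w,\Lambda)=0$. So it is projective, and it is determined by its
dimension vector. For the image $\xi\in\mathbb E$ the module $N_\xi$ is an
extension of $P_w$ by $G$, hence $N_\xi\cong P_w\oplus M_n$. This proves (a).

Conversely, suppose that $N_\xi\cong P_w\oplus M_n$ and that the unique
submodule isomorphic to $M_n$ meets $\Lambda^w$ trivially, which is an open
condition. Then $\xi$ comes from exactly one point of the kind just described.
Thus $Z$ resolves an irreducible component of the preimage of
$\clo{P_w\oplus M_n}$, and $R\Gamma(Z,\cO)$ is a direct factor of the pull-back
of $\cR_{P_w\oplus M_n}$ to $\mathbb E$. In (b) this pull-back is (very) good
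everywhere, since every $N_\xi$ degenerates into the split extension. Hence
$(\tau M_n,\tau F_n)=(\tau^{n+1}M,\tau^{n+1}F)$ is (very) good. Now apply lemmas
\ref{reflect} and \ref{koszul}~(b).
\end{pf}

\section{Singularities and representation type}

\begin{thm}\label{thm_preproj}
Let $Q$ be tame or wild. If $M$ is preprojective or preinjective, then
$\clo{M}$ is normal and has rational singularities.
\end{thm}

\begin{pf}
By duality we may assume $\tau^nM=0$ for some $n$. The pair $(0,\tau^nE^0(M))$
is very good, since its variety $\Sigma$ is a point. Lemmas \ref{reflect} and
\ref{koszul}~(b) apply.
\end{pf}

For tame $Q$ let $\delta$ be the null root. We normalise the defect to be
positive on preinjective modules. We write $M=P\oplus R\oplus I$ for the
decomposition into preprojective, regular and preinjective parts. The regular
modules form an abelian category which is a product of tubes, and the simple
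objects of each tube have dimension vectors adding up to $\delta$. A general
module of dimension vector $\delta$ is simple regular and homogeneous.

The modules of dimension vector $\delta$ which embed into a given module form a
constructible set. So either almost all homogeneous simple regular modules
embed, or only finitely many do. The same holds for quotients.

The following proposition is proved in section 4.

\begin{prop}\label{core}
Let $Q$ be tame, $R$ regular, $I$ preinjective and $F\supset R\oplus I$
injective. If $n$ is large, then for all large $w$ the complex
$\cR_{P_w\oplus\tau^n(R\oplus I)}$ has the following properties at the point
$\Lambda^w\oplus\tau^nF$.
\begin{enumerate}
\item[(a)] It is good if $I$ is rigid.
\item[(b)] It is very good if a general module of dimension vector $\delta$
does not embed into $I$.
\end{enumerate}
\end{prop}

\begin{thm}\label{thm_tame}
The quiver $Q$ is tame if and only if the normalisation of every orbit closure
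has rational singularities. If $Q$ is wild, this fails already for the direct
sum of a suitable projective and a suitable injective module.
\end{thm}

\begin{pf}
Let $Q$ be tame. By proposition \ref{core}~(a) and lemma \ref{transfer}, $\cR_M$
is good whenever the preinjective part of $M$ is rigid. Applying this to the
opposite quiver, we see that $\cR_M$ is good whenever the preprojective part is
rigid. This includes all the modules $P_w\oplus\tau^nM'$. A second application
of lemma \ref{transfer} shows that $\cR_M$ is good for every $M$.

Let $Q$ be wild. The resolution below is defined over $\mathbb Q$, so we may
assume $k=\mathbb C$. Let $X$ be a general representation of dimension vector
$(3,3)$ of the quiver with three parallel arrows. Its submodules $U$ of
dimension vector $(1,2)$ form a smooth intersection of three divisors of type
$(1,1)$ in $\mathbb P^2\times\mathbb P^2$, which is an elliptic curve $C$.

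There are full exact embeddings of the representations of that quiver into the
finite-dimensional modules over the free algebra on two generators, and of
those into the $\Lambda$-modules \cite[XVIII, XIX]{SS}. Let $\Theta$ be the
composition. Its values are regular, because every nonzero module over the free
algebra has self-extensions.

Put $N=D\Lambda^w\oplus\Theta X\oplus\Lambda^w$ and
$G_U=D\Lambda^w\oplus\Theta U$. The dimension vectors of the indecomposable
injectives form a $\mathbb Z$-basis, and so do those of the projectives. So for
large $w$ we have $\dv G_U=\dv I$ and $\dv N/G_U=\dv P$ with $I$ injective and
$P$ projective. The variety of all points of $\Rep(\dv N)$ together with a
submodule of dimension vector $\dv I$ is then a resolution
$\pi:Z\to\clo{P\oplus I}$. The tangent space of $\pi^{-1}(N)$ at $G_U$ is
\[ \Hom(G_U,N/G_U)=\Hom(U,X/U)=T_UC .\]
Hence $C$ is a connected component of $\pi^{-1}(N)$. In the analytic topology
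the surjection
\[ (R^1\pi_*\mathbb C)_N=H^1(\pi^{-1}(N),\mathbb C)\to H^1(C,\cO_C)\neq0 \]
factors through $(R^1\pi_*\cO_Z)_N$. So $\cR_{P\oplus I}$ is not good.
\end{pf}

\begin{thm}\label{thm_normal}
For a module $M$ over a tame quiver the following are equivalent.
\begin{enumerate}
\item[(a)] $\clo{M}$ is normal and has rational singularities.
\item[(b)] $\clo{M}$ is normal.
\item[(c)] $\clo{M}$ is Cohen--Macaulay.
\item[(d)] $\clo{M}$ is unibranch.
\item[(e)] A general module of dimension vector $\delta$ is not a submodule of
$M$, or it is not a quotient of $M$.
\end{enumerate}
\end{thm}

\begin{pf}
Proposition \ref{core}~(b), lemma \ref{transfer} and duality show that (e)
implies (a). Clearly (a) implies (b) and (c), and (b) implies (d). It remains to
show that (c) and (d) fail if (e) does.

Let $Y$ be the variety of triples $(N,G\subset G^+)$ such that $G$, $G^+/G$ and
$N/G^+$ lie in $\clo{I}$, $\clo{R}$ and $\clo{P}$ respectively. It is
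irreducible, and locally it is the product of these three closures with a
smooth variety. The projection $\rho:Y\to\clo{M}$ is projective and birational.
Let $\Omega\subset Y$ be the open set where $G$ has no preprojective summand,
$G^+/G$ is regular, $N/G^+$ has no preinjective summand, and neither $G$ nor
$N/G^+$ has a summand in a tube meeting $R$.

We determine the fibre of $\rho$ through a point of $\Omega$. Let $T$ and $T'$
be the regular parts of $G$ and $N/G^+$. The preinjective part $I''$ of $N$ is
that of $G$, and it has the defect of $I$. The regular part of $N$ is
$R''\oplus T''$, where $R''\cong G^+/G$ and $T''$ is an extension of $T'$ by
$T$. Here we use that a regular degeneration of $R$ has the same regular
composition factors as $R$. Indeed, the multiplicity of a factor is $[X,-]$ for
a long uniserial regular module $X$, so it cannot drop.

A submodule of $N$ with the defect of $I''$ is the sum of $I''$ and a regular
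submodule of $R''\oplus T''$. Therefore the whole fibre lies in $\Omega$, and
each of its points is determined by a regular submodule of $T''$ of dimension
vector $\dv T$. If $T=0$ or $T'=0$, the fibre is a single point. Otherwise
$G\not\cong I$ and $N/G^+\not\cong P$. So in the open set $\rho(\Omega)$ the
points with more than one preimage have codimension at least two.

If (e) fails, almost all homogeneous simple regular modules $H$ fit into exact
sequences
\[ 0\to H\to I\to I'\to0,\qquad 0\to P'\to P\to H\to0 .\]
There are only finitely many possibilities for the preinjective module $I'$ and
the preprojective module $P'$. So we can choose $H_1\not\cong H_2$ outside the
tubes of $R$ which give the same $I'$ and $P'$. Then
$N=P'\oplus R\oplus H_1\oplus H_2\oplus I'$ lies in $\rho(\Omega)$ and has
exactly two preimages, given by $G=I'\oplus H_1$ and $G=I'\oplus H_2$. Thus the
henselisation of $\clo{M}$ at $N$ is a union of two closed subsets of full
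dimension which meet in codimension at least two. It is reducible, and by
Hartshorne's connectedness theorem \cite{Ha} it is not Cohen--Macaulay.
\end{pf}

Condition (e) concerns embeddings into $I$ and quotients of $P$, so normality
does not depend on the regular part. In type $\tilde A$ the condition takes a
very simple form.

\begin{kor}
Over a quiver of type $\tilde A_n$ the variety $\clo{P\oplus R\oplus I}$ fails
to be normal if and only if both $P$ and $I$ are sincere.
\end{kor}

\begin{pf}
Let $H$ be homogeneous simple regular, so $\dim H_x=1$ for all $x$. An
indecomposable preinjective module $J$ has defect one. So there is a nonzero map
$H\to J$, and it is injective or surjective. In both cases it is nonzero at
every vertex of the support of $J$. Hence $H$ embeds into $I$ exactly when $I$
is sincere. The statement for $P$ is dual.
\end{pf}

\section{Removing the regular part}

In this section $Q$ is tame and we prove proposition \ref{core}. We begin with
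an outline. Dividing repeatedly by the regular socle turns
$P_w\oplus\tau^n(R\oplus I)$ into a module without regular summands. Lemma
\ref{step} shows that a (very) good complex stays so when one socle layer is put
back, provided that it satisfies a weight bound, and that the bound is
inherited. In case (a) we start this induction with the theorem of L\H{o}rincz
and Weyman. In case (b) we start with a very good complex which comes from maps
into $N$ instead of submodules of $N$. Lemma \ref{inj} shows that, after enough
layers have been added, all these maps are injective.

Let $\cS$ be the set of simple regular modules in finitely many tubes, among
them all non-homogeneous tubes and all tubes meeting $R$. For $S,S'\in\cS$ the
number $[S',S]^1$ is one if $S\cong\tau S'$ and zero otherwise. If the
evaluation map $\bigoplus_{S\in\cS}\Hom(S,N)\otimes S\to N$ is injective, we
call its image $\soc N$.

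Let $\cU_n$ consist of the modules $N$ with $\Hom(\tau^iD\Lambda,N)=0$ for
$0\le i<n$. This class is open, and closed under submodules and extensions. It
contains $\tau^nF$ and all modules without preinjective summands. On $\cU_n$ the
functor $\tau^{-n}$ is exact and is defined in families. Let $\cU_{n,c}$ be the
open subset where $[S,N]\le c$ for all $S\in\cS$.

For preinjective $J$ consider the universal extension
\[ 0\to\bigoplus_{S\in\cS}D\Ext^1(J,S)\otimes S\to J^+\to J\to0 .\]
The module $J^+$ has no nonzero map to a simple regular module, so it is
preinjective. By Auslander--Reiten duality the connecting maps for $\Hom(S,-)$
are bijective, so the left term is $\soc J^+$. As
$[J,S]^1=-\langle J,S\rangle$, the construction works in families. It therefore
preserves degenerations between preinjective modules.

\begin{lem}\label{socle}
\begin{enumerate}
\item[(a)] For every $n'$ there is an $n$ such that $\soc N$ is defined and
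$N/\soc N\in\cU_{n'}$ for all $N\in\cU_n$.
\item[(b)] Let $\soc M$ be defined and $M_1=M/\soc M$. Then
$[M_1,S]^1\le[S,M]$ for $S\in\cS$, and a general extension of $M_1$ by $\soc M$
is isomorphic to $M$.
\item[(c)] If in (b) the module $M$ is preinjective, then $M\cong M_1^+$. If it
is also rigid, then so is $M_1$.
\end{enumerate}
\end{lem}

\begin{pf}
(a) We may assume that $N$ is indecomposable, and only the preinjective case is
not clear. There the source of the evaluation has dimension at most some $c$
independent of $N$. Choose $n$ so that no module in $\cU_n$ has a nonzero
preinjective submodule of dimension at most
$c+\sum_{i<n'}\dim\tau^iD\Lambda$. Then the image of the evaluation is regular.
So its kernel is regular and contains no $S\in\cS$, hence it is zero. If
$\tau^iD\Lambda\to N/\soc N$ were nonzero for some $i<n'$, the preimage in $N$
of its image would have positive defect. This contradicts the choice of $n$.

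(b) Put $U_S=\Hom(S,M)$. Auslander--Reiten duality identifies
$\Ext^1(M_1,\soc M)$ with the space of families of connecting maps
\[ \Hom(\tau^{-1}S,M_1)\to\Ext^1(\tau^{-1}S,\soc M)\cong U_S .\]
For the extension $M$ all these maps are injective. Such families form a dense
orbit of $\prod\GL(U_S)$.

(c) Now the connecting maps are bijective, so the extension is universal. Let
$J$ be the rigid preinjective module of dimension vector $\dv M_1$. Then $J^+$
degenerates into $M$. For rigid $M$ this gives $J^+\cong M$, hence $J\cong M_1$.
\end{pf}

Let $n,n'$ be as in part (a) and let $m\in\mathbb N^{\cS}$. Let $\cH_m$ be the
stack of exact sequences
\[ 0\to\bigoplus_S U_S\otimes S\to N\to N'\to0,\qquad
   \dim U_S=m_S,\quad N\in\cU_n ,\]
and let $p,q$ send a sequence to $N$ and $N'$. The morphism $q$ is smooth, and
its nonempty fibres are irreducible.

To describe $p$, fix projective resolutions
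$0\to P^1_S\xrightarrow{\iota}P^0_S\to S\to0$. For $N\in\Rep(d)$ the spaces
$A_S=\Hom(P^0_S,N)$ and $B_S=\Hom(P^1_S,N)$ depend only on $d$, and $\Hom(S,N)$
is the kernel of $\iota^*:A_S\to B_S$. So $\cH_m$ is the zero scheme of the
maps $U_S\to B_S$ in the bundle over $\cU_n$ whose fibre is the product of the
Grassmannians of the $A_S$. This section is transversal, because
$\Ext^1(N,N)\to\Ext^1(\bigoplus U_S\otimes S,N)$ is onto.

We put $\Phi_m\cF=Rp_*q^*\cF$. By lemma \ref{socle}~(b) we have
\begin{equation}\label{hall}
 \cR_M=\Phi_m\cR_{M/\soc M}\quad\text{on }\cU_n,\qquad
 \text{if }M\in\cU_n\text{ and }m_S=[S,M].
\end{equation}

\begin{defn}
Let $e\in\mathbb N^{\cS}$. A complex $\cF$ is \emph{$e$-bounded} on an open set
of $\cM$ if, for every $S\in\cS$ and every module $N\oplus S^t$ in this set, the
scaling of $S^t$ has weights at least $-e_St-\binom t2$ on $\cF(N\oplus S^t)$.
\end{defn}

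\begin{lem}\label{step}
Let $\cF$ be (very) good and $e$-bounded on $\cU_{n',3c}$, and let $m\ge e$.
Then $\Phi_m\cF$ is (very) good and $e'$-bounded on $\cU_{n,c}$, where
$e'_S=m_{\tau^{-1}S}$.
\end{lem}

\begin{pf}
Let $X_1\subset\Rep(d)$ be an affine open set whose points lie in $\cU_{n,c}$.
We may assume $m_S\le\dim A_S$. Choose spaces $L_S$ of dimension
$\dim A_S-m_S$ and put $\Gamma=\prod\GL(L_S)$. Let
\[ Y\subset X_1\times\prod_S\Hom(A_S,L_S)\times\Hom(L_S,B_S) \]
be the affine scheme given by the equations $b_Sa_S=\iota^*$.

\emph{The scheme $Y$ is a complete intersection.} Consider the locus where
$a_S$ has corank $t_S$ for all $S$. Its points are given by the point
$(N,\ker a)$ of $\cH_{m+t}$, by embeddings $A_S/\ker a_S\to L_S$, and by the
values of the $b_S$ on complements of the images. Write $\alpha,\beta,l$ for the
dimensions of $A,B,L$ and omit the index $S$. If the locus is not empty, its
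dimension exceeds $\dim X_1$ by
\[ \sum_S\big((m+t)(l-t-\beta)+(l-t)l+t\beta\big)
  =\sum_S\big(l\alpha+l\beta-\alpha\beta-t(m+t)\big).\]
So the equations form a regular sequence.

\emph{A family of modules over $Y$.} Let $N_L$ be the quotient of
$N\oplus\bigoplus L_S\otimes P^0_S$ by the elements $(b_S(v)(u),-v\otimes\iota u)$
with $v\in L_S$ and $u\in P^1_S$. It is an extension of
$\bigoplus L_S\otimes S$ by $N$. By the equations of $Y$, the rule
$f\otimes u\mapsto(f(u),-a_S(f)\otimes u)$ for $u\in P^0_S$ induces a map
$\bigoplus A_S\otimes S\to N_L$. Its kernel lies in
$\bigoplus\ker a_S\otimes S$, where it is the evaluation. So it is injective at
every point, and its cokernels form a $\Gamma$-equivariant family $\cN$ over
$Y$. At each point $z$ there is an exact sequence
\[ 0\to\bigoplus\ker a_S\otimes S\to N\to\cN_z\to
   \bigoplus\coker a_S\otimes S\to0 .\]
Thus $\cN_z$ is filtered by $N/\soc N$ and regular modules. Since
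$\dim\coker a_S\le\dim\ker a_S\le c$, we get $\cN_z\in\cU_{n',3c}$. Hence
$\cF(\cN)$ is (very) good on $Y$.

\emph{Comparison of cohomology.} Let $Y^\circ$ be the set where all $a_S$ are
onto. It is a principal $\Gamma$-bundle over $p^{-1}(X_1)$, and $\cN$ restricts
to the universal quotient. We claim that
\[ R\Gamma(X_1,\Phi_m\cF)=R\Gamma(Y^\circ,\cF(\cN))^\Gamma
   \cong R\Gamma(Y,\cF(\cN))^\Gamma .\]
We impose surjectivity for one $S$ at a time, applying lemma \ref{weights}~(b)
to the direct image of $\cF(\cN)$ in the ambient space. The equations of $Y$
have weight zero. If $L_S=L'\oplus C$, $\im a_S=L'$ and $b_S(C)=0$, then
$\cN_z=N'\oplus(C\otimes S)$, and the scaling of $C$ acts trivially on $N'$. So
the weights are at least $-e_St-\binom t2>-t(m_S+t)$, and the claim follows.

Since $Y$ is affine and $\Gamma$ is reductive, $\Phi_m\cF$ is good. By the first
fundamental theorem of invariant theory, $k[Y]^\Gamma$ is generated over
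$k[X_1]$ by the entries of the $b_Sa_S$. So it is a quotient of $k[X_1]$, and
$\Phi_m\cF$ is very good if $\cF$ is.

\emph{The weight bound.} At a module $N\oplus S^t$ we apply lemma
\ref{weights}~(a) to the product of the Grassmannians. At a fixed point of the
zero scheme we have $U_{S'}=U'_{S'}\subset\Hom(S',N)$ for $S'\neq S$, and
$U_S=U'_S\oplus k^{t_1}$ with $U'_S\subset\Hom(S,N)$. The quotient is
$N'\oplus S^{t_2}$ with $t_1+t_2=t$. The positive tangent weights and the Koszul
complex together contribute at least
\[ t\sum_{S'}\dim U'_{S'}\,\langle S',S\rangle-t_1\dim U'_S
   =(m_S-t_1)t_2-t\dim U'_{\tau^{-1}S}.\]
The complex $\cF$ contributes at least $-e_St_2-\binom{t_2}2$. As $m_S\ge e_S$
and $t_1t_2+\binom{t_2}2\le\binom t2$, the sum is at least
$-m_{\tau^{-1}S}\,t-\binom t2$.
\end{pf}

We now fix the data for the proof of proposition \ref{core}. Let $\ell_0$ be the
regular length of $R$. Put $\ell=\ell_0+|\cS|$ and choose $c\ge[S,F]$ for all
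$S\in\cS$. We choose $n_\ell\ge1$ large, as specified below, and then
$n_{\ell-1},\dots,n_0$ by lemma \ref{socle}~(a). Let $n\ge n_0$ be so large that
$\dim\tau^{-n}X>\dim(R\oplus I)$ for every nonzero preprojective module $X$.
Define
\[ M_0=P_w\oplus\tau^n(R\oplus I),\quad M_j=M_{j-1}/\soc M_{j-1},\quad
   m^j_S=[S,M_{j-1}],\quad e^j_S=[M_j,S]^1 .\]
Let $I^j$ be the preinjective part of $M_j$ and put $J=I^\ell$. Then
$M_\ell=P_w\oplus J$ and $I^{j-1}=(I^j)^+$. We have $e^j\le m^j$ by lemma
\ref{socle}~(b), and $m^j_{\tau^{-1}S}=e^{j-1}_S$ by Auslander--Reiten duality.
Both $M_0$ and $N_0=\Lambda^w\oplus\tau^nF$ lie in $\cU_{n_0,c}$. So lemma
\ref{step} gives:

\begin{quote}
$(*)$ If $\cF$ is (very) good and $e^\ell$-bounded on $\cU_{n_\ell,3^\ell c}$,
then $\Phi_{m^1}\cdots\Phi_{m^\ell}\cF$ is (very) good at $N_0$.
\end{quote}

\noindent{\em Proof of proposition \ref{core} (a).}\hspace*{6pt}
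By lemma \ref{socle}~(c) the module $J$ is rigid. Hence $\clo{P_w\oplus J}$ is
resolved by the variety of all modules together with a submodule of dimension
vector $g=\dv J$. L\H{o}rincz and Weyman \cite[section 3]{LW} prove that, over a
tame quiver, the normalisation of an orbit closure with such a resolution has
rational singularities. So $\cF=\cR_{M_\ell}$ is good. By (\ref{hall}) and $(*)$
it remains to check the weight bound. If $J=0$ then $\cF=\cO$, so we assume
$J\ne0$.

The fibre $\cF(N\oplus S^t)$ is the cohomology of the Koszul complex which cuts
out the submodules in a product of Grassmannians. A fixed submodule has the form
$G\oplus C$ with $G\subset N$ and $C\subset S^t$. Its contribution in lemma
\ref{weights}~(a) is at least $\langle G,S^t/C\rangle$. We have
$C\cong X\oplus S^{t_1}$ with $X$ preprojective. With $t_2=t-t_1$ and
$\dv G=g-\dv C$ we obtain
\begin{align*}
 \langle G,S^t/C\rangle={}&t_2\langle J,S\rangle-t_1t_2\langle S,S\rangle
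   +\langle X,X\rangle\\
 &+\big(-\langle J,X\rangle-t_2\langle X,S\rangle+t_1\langle S,X\rangle\big).
\end{align*}
The first line is at least $-e^\ell_St-\binom t2$. The bracket is additive in
$X$, so it suffices to show that it is nonnegative for indecomposable $X$.
There $\langle X,S\rangle$ and $\langle S,X\rangle$ are bounded, because $S$ is
$\tau$-periodic, and $t\le3^\ell c$. On the other hand
$-\langle J,X\rangle=[X,\tau J]$ is at least a coordinate of some
$\dv\tau^iI_x$ with $i>n_\ell$. All these coordinates tend to infinity with $i$,
since there are only finitely many roots modulo $\delta$. So the bracket is
nonnegative once $n_\ell$ is large in terms of $Q$, $\ell$ and $c$. This is how
we choose $n_\ell$.\hspace*{12pt}$\Box$\medskip

The hypothesis of part (b) enters through the following lemma.

\begin{lem}\label{inj}
Suppose that a general module of dimension vector $\delta$ does not embed into
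$I$. Let $0=Y_0\subset\dots\subset Y_\ell\subset\tau^nF$ be submodules with
$Y_j/Y_{j-1}\cong\bigoplus S^{m^j_S}$. Let $J'$ be a preinjective degeneration
of $J$, and let $f:J'\to\tau^nF/Y_\ell$ be a map whose kernel has no
preinjective summand. Then $f$ is injective.
\end{lem}

\begin{pf}
We first show that $\ker f$ is regular. Let $G\to\tau^nF$ be the pull-back of
$f$. It has the same kernel, and $\dv G=\dv\tau^n(R\oplus I)$. The kernel and
the image lie in $\cU_n$. So $\tau^{-n}\ker f$ embeds into $\tau^{-n}G$, which
has the dimension of $R\oplus I$. By the choice of $n$ the kernel has no
preprojective summand.

Put $J_\ell=J'$ and $J_{j-1}=J_j^+$. Then $J_j$ is a preinjective degeneration
of $I^j$. By the universal property of these extensions, $f_\ell=f$ lifts
successively to maps $f_j:J_j\to\tau^nF/Y_j$, where $f_{j-1}$ restricts to a map
$u_j:\soc J_{j-1}\to Y_j/Y_{j-1}$. The kernels $X_j$ of the $f_j$ fit into exact
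sequences
\[ 0\to\ker u_j\to X_{j-1}\to X_j\to\coker u_j .\]
So they are all regular. Let $S$ be a regular composition factor of $X_j$.
\begin{itemize}
\item If $S\notin\cS$, then $S$ occurs in $X_{j-1}$ by the exact sequence.
\item If $j>\ell_0$, then $S$ occurs in $X_{j-1}$. Indeed $M_{j-1}$ has no
regular summand, so the source and the target of $u_j$ are isomorphic. Hence
$\ker u_j\cong\coker u_j$.
\item If $S\in\cS$, then $\tau S$ occurs in $X_{j-1}$. To see this, let
$X\subset J_{j-1}$ be the preimage of the part of $X_j$ lying in the tubes of
$\cS$. Its regular socle is $\soc J_{j-1}$. Being a sum of uniserial regular
modules, it has regular radical isomorphic to $\tau(X/\soc X)$. The map
$f_{j-1}$ sends $X$ into $Y_j/Y_{j-1}$, so it kills this radical.
\end{itemize}
Suppose that $X_\ell\neq0$. Since $\ell-\ell_0=|\cS|$ and all tubes outside
$\cS$ are homogeneous, the composition factors of $X_0$ include all simple
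objects of some tube. The modules $X_0$ and $J_0/X_0\subset\tau^nF$ lie in
$\cU_n$. Applying $\tau^{-n}$, we get a regular submodule $X$ of a preinjective
degeneration $I'$ of $I$, where $\dv X=\delta+\dv X'$ for some regular module
$X'$.

As $\Ext^1(X,I')=0$, the homomorphism spaces form a vector bundle near the point
$(X,I')$ of $\Rep(\dv X)\times\clo{I}$. Injectivity is open, so a general module
of dimension vector $\dv X$ embeds into $I$. There are no extensions in either
direction between $X'$ and a general module of dimension vector $\delta$. Hence
a general module of dimension vector $\dv X$ has a general module of dimension
vector $\delta$ as a summand. This contradicts the hypothesis.
\end{pf}

\noindent{\em Proof of proposition \ref{core} (b).}\hspace*{6pt}
Choose $s$ so that every indecomposable preinjective module of dimension at most
$\dim J$ has the form $\tau^iI_x$ with $i\le s$. The tilting module
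$T=\tau^sD\Lambda$ defines a functor $X\mapsto\tilde X=\Hom(T,X)$ with values in
$\Lambda$-modules. It restricts to an exact equivalence from the sums of the
$\tau^iI_x$ with $i\le s$ to the modules killed by $\tau^{s+1}$. It takes
$\tau^iD\Lambda$ to $\tau^{i-s}\Lambda$, and both it and its inverse are defined
in families.

\emph{The starting complex.} Let $d=\dv M_\ell$ and $E^i=E^i(M_\ell)$. As $J$
has no injective summand, $\tau^s\tilde J=0$. So $(\tilde J,\tilde E^0)$ is very
good by lemma \ref{reflect}. Lemma \ref{koszul}~(a) gives a very good complex on
$\Hom(\tilde E^0,\tilde E^1)=\Hom(E^0,E^1)$. Let $\cF$ be its pull-back to
$\Rep(d)$ along $N\mapsto\varphi_N$. It is equivariant and very good.

A point of $\Sigma=\Sigma(\tilde J,\tilde E^0)$ gives a preinjective
degeneration $J'$ of $J$ and a map $f:J'\to E^0$ with $\tilde f$ injective. By
the choice of $s$, this injectivity means that $\ker f$ has no preinjective
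summand. The complex $\cF$ is the direct image of the Koszul complex of the
section $\varphi_Nf$ of $\Hom(J',E^1)$ on $\Rep(d)\times\Sigma$. The section
vanishes where $f$ maps into $N$.

\emph{The weight bound.} At a module $N\oplus S^t$ such an $f$ has image in $N$,
because $\Hom(J',S)=0$. So lemma \ref{weights}~(a) bounds the weights of
$\cF(N\oplus S^t)$ from below by
\[ [J',E^0(S^t)]-[J',E^1(S^t)]=t\langle J,S\rangle=-e^\ell_St .\]
By $(*)$ the complex $\cF'=\Phi_{m^1}\cdots\Phi_{m^\ell}\cF$ is very good at
$N_0$.

\emph{Identification with $\cR_{M_0}$.} By flat base change $\cF'$ is again the
direct image of a Koszul complex. Its zero scheme $Z$ is proper over
$\cU_{n_0,c}$. It parametrises a module $N$, a flag
$Y_1\subset\dots\subset Y_\ell\subset N$ with factors $\bigoplus S^{m^j_S}$, and
a point of $\Sigma$ for which $f$ maps into $N/Y_\ell$. Over $N_0$ the flag lies
in $\tau^nF$, and $f$ has image in $\tau^nF/Y_\ell$. So $f$ is injective by
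lemma \ref{inj}. By properness the same holds over an open neighbourhood
$\Omega$ of $N_0$ in $\cM$, and $\Omega$ contains $M_0$.

Where $f$ is injective the section is transversal, because
$\Ext^1(N/Y_\ell,N/Y_\ell)\to\Ext^1(J',N/Y_\ell)$ is onto and the morphisms $q$
are smooth. This part of $Z$ is also irreducible. Indeed, it is open in the
space obtained by choosing a point of $Z_{\tilde J}$ over a module killed by
$\tau^{s+1}$, then a module of dimension vector $\dv P_w$, then an extension of
the latter by $J'$, and then $\ell$ further extensions. At a general point
$N/Y_\ell\cong P_w\oplus J$, and so $N\cong M_0$ by lemma \ref{socle}~(b). There
the flag is the socle series and $J'$ is the preinjective part of $N/Y_\ell$.

Hence $Z$ is a resolution of $\clo{M_0}$ over $\Omega$, and the Koszul complex
resolves $\cO_Z$ there. We conclude that $\cR_{M_0}=\cF'$ on $\Omega$, so
$\cR_{M_0}$ is very good at $N_0$.\hspace*{12pt}$\Box$

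\end{document}
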